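\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\YY}{\mathcal Y}
\newcommand{\md}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\Large\bf Automorphism Groups and Self-Extensions of the Vacuum Module for Vertex Operator Algebras}
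\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We identify the outer derivations of a simple, self-dual, $C_2$-cofinite vertex operator algebra $V$ of CFT type with $\Ext^2(V,V)$. Thus the inner automorphisms have finite index in $\Aut(V)$ exactly when this space vanishes. We also prove the Dong--Griess conjecture, that all derivations of a rational vertex operator algebra are inner, for every finitely strongly generated $V$, without assuming $C_2$-cofiniteness.
\end{abstract}

\section{Introduction}

The weight one vectors $a$ of a vertex operator algebra $V$ of CFT type give automorphisms $e^{a_0}$, which generate a normal subgroup $N$ of $\Aut(V)$. For a lattice vertex operator algebra, Dong and Nagatomo [DN] proved that $\Aut(V_L)=N\cdot O(\hat L)$. In particular $\Aut(V_L)/N$ is finite, and they suggested that this might hold in general. Dong and Griess [DG] showed that $\Aut(V)$ is an algebraic group when $V$ is finitely generated, and conjectured that $N$ is its identity component when $V$ is rational. Some hypothesis is needed. The triplet algebra $W(p)$ is simple, self-dual and $C_2$-cofinite [AM] and has no weight one vectors, yet its automorphism group is $PSL_2(\C)$ [ALM].

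The strongest result so far is due to Han [Ha2], who proved the conjecture when $V$ is both rational and $C_2$-cofinite. The earlier preprint [Ha1] announces it for all rational $V$. Its last step passes a limit through an infinite sum without justification, and we do not regard it as settling the general case.

This paper removes each of the two hypotheses of [Ha2] in turn. If $V$ is simple, self-dual and $C_2$-cofinite, but not necessarily rational, we obtain an exact sequence
\[
0\to V_1\to\Der(V)\to\Ext^2(V,V)\to0 .
\]
This computes the dimension of $\Aut(V)$ and gives a necessary and sufficient condition for $\Aut(V)/N$ to be finite. If $V$ is rational, we replace $C_2$-cofiniteness by the weaker condition of finite strong generation and show that $\Aut(V)/N$ is finite. On the way we prove Zhu's modular invariance theorem [Z] under this weaker condition.

Both results come from one statement: every derivation is the zero mode of a vector in some module containing $V$. A link between outer symmetries and self-extensions of the vacuum module is expected in physics, where these extensions are conjectured to describe the bulk operators of a three-dimensional theory [CG], [BF].

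Our starting point is Han's. We deform Zhu's relations by a derivation, and we use his trace identity (Lemma \ref{trace}) and his idea of testing linear relations with it. Producing twisted objects by a modular transformation goes back to [DLM2]. We also use Li's regular representation [Li3] and $\Delta$-operators [Li2], and McRae's rigidity theorem [Mc]. The new steps are the construction of the vector in an arbitrary module, the conversion of pseudo-traces into ordinary traces by inserting a projective module, and an analytic argument which takes the place of $C_2$-cofiniteness.

We do not prove the Dong--Griess conjecture in full. Rational vertex operator algebras are finitely generated [DZ], but we do not know that they are finitely \emph{strongly} generated. This is the only extra assumption left, and it enters through the growth estimate of Lemma \ref{growth}.

\section{Automorphism groups}

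Subsection 2.1 collects the facts on modules that we use, and Subsection 2.2 states the main theorem. In Subsection 2.3 we describe extensions of $V$ by means of zero modes. In Subsection 2.4 we realize a derivation as a zero mode and prove the theorem, assuming one proposition which is established in Section 3.

\subsection{Modules and finiteness conditions}

Throughout, $V=\bigoplus_{n\ge0}V_n$ is a vertex operator algebra of central charge $c$ with $V_0=\C\1$, and $\chi:V\to\C$ is the coefficient of $\1$. For homogeneous $a$ put $a(k)=a_{\wt a-1+k}$ and $o(a)=a(0)$, and extend these linearly. We call $V$ \emph{finitely strongly generated} if it is spanned by the vectors $X^1_{-n_1}\cdots X^s_{-n_s}\1$ with $n_j\ge1$ and the $X^j$ in a fixed finite set of homogeneous vectors. Every $C_2$-cofinite $V$ has this property. We assume one of the following.
\begin{itemize}
\item[(A)] $V$ is simple, self-dual and $C_2$-cofinite.
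\item[(B)] $V$ is rational and finitely strongly generated.
\end{itemize}
Let $\CC$ be the category of $V$-modules $F$ of finite length which are direct sums of finite-dimensional generalized $L(0)$-eigenspaces $F_{[\mu]}$, with $\re\mu$ bounded below. All Ext groups are taken in $\CC$.

In case (A), every finitely generated weak module lies in $\CC$ and is $C_2$-cofinite ([ABD], [Mi], [Hu1]). By [Hu1] and [Mc], $\CC$ is a finite rigid tensor category with unit $V$, and $\Hom(P\boxtimes W,X)$ is the space of logarithmic intertwining operators of type $\binom{X}{P\,W}$. It follows [EGNO, Chapter 4] that $\boxtimes$ is exact, that $P\boxtimes W$ is projective whenever $P$ is, and that $\Ext^1(V,V)=0$.

In case (B), $V$ is simple and $\CC$ is semisimple. There are finitely many irreducible modules $W_1=V,\dots,W_r$, they lie in $\CC$, and Zhu's algebra is $A(V)=V/O(V)=\bigoplus_i\End W_i(0)$ ([Z], [DLM1]).

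For a weak module $F$ and $J\in F$, define $J_n:V\to F$ by
\begin{equation}\label{skew}
\sum_nJ_na\,z^{-n-1}=e^{zL(-1)}Y(a,-z)J .
\end{equation}
This makes $V\oplus F$ a vertex algebra in which all products of two elements of $F$ vanish. If $\sigma\in F$ and $L(-1)\sigma=0$, then $a\mapsto a_{-1}\sigma$ is a module map $V\to F$. Both facts are in [Li1].

\subsection{Derivations and automorphisms}

A derivation is a linear map $D:V\to V$ with $D(a_nb)=(Da)_nb+a_nDb$ and $D\omega=0$. By [DG], $\Aut(V)$ is an algebraic group whose Lie algebra is the space $\Der(V)$ of derivations.

\begin{theorem}\label{main}
Let $V$ satisfy {\rm(A)} or {\rm(B)}. Then there is an exact sequence
\[
0\to V_1\to\Der(V)\to\Ext^2(V,V)\to0
\]
whose first map is $a\mapsto a_0$. Hence
\[
\dim\Aut(V)=\dim V_1+\dim\Ext^2(V,V),
\]
and $\Aut(V)/N$ is finite if and only if $\Ext^2(V,V)=0$. In case {\rm(B)} every derivation is inner, $N$ is the identity component of $\Aut(V)$, and $\Aut(V)/N$ is finite.
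\end{theorem}

For $W(p)$ the sequence identifies $\Ext^2(V,V)$ with $\mathfrak{sl}_2$. The main input for the theorem is the following proposition, proved in Section 3.

\begin{proposition}\label{func}
Let $D\in\Der(V)$. There are a surjection $\pi:P\to V$ in $\CC$, a linear functional $\lambda$ on $P$ and an integer $d\ge1$ with the following property. For homogeneous $a\in V$ and $w\in P$ put
\[
\rho(a,w)=\lambda(Y(a,x)w)+\log(1+x)\,\chi\pi(Y(Da,x)w).
\]
Then $(1+x)^{\wt a+d-1}\rho(a,w)$ is a Laurent polynomial in $x$ of degree at most $2d-2$.
\end{proposition}

\subsection{Extensions of the vacuum module}

\begin{lemma}\label{ext}
For $F\in\CC$ we have
\[
\Ext^1(V,F)\cong\{J\in F_{[1]}\mid J_0=0\}/L(-1)F_{[0]}.
\]
\end{lemma}

\begin{proof}
Given $0\to F\to E\to V\to0$, lift $\1$ to $\sigma\in E_{[0]}$. Then $L(-1)\sigma$ lies in $F_{[1]}$ and has zero mode $0$. Its class does not depend on $\sigma$ and depends linearly on the extension. If the class vanishes, we can choose $\sigma$ with $L(-1)\sigma=0$, and the extension splits.

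Conversely, let $J\in F_{[1]}$ satisfy $J_0=0$. On the vertex algebra $V\oplus F$ put $\Delta(z)=1+\Res_u\log(1+u/z)Y(J,u)$. Since $J_0=0$ and
\[
\log(1+(x+u)/z)=\log(1+x/z)+\log(1+u/(z+x)),
\]
the commutator formula gives $\Delta(z)Y(a,x)=Y(\Delta(z+x)a,x)\Delta(z)$. Also $\Delta(z)\1=\1$. As in [Li2], the fields $Y(\Delta(z)a,z)$ are therefore local and weakly associative. They define on $V\oplus F$ an extension $E$ of $V$ by $F$ with the same grading. In $E$,
\[
L(-1)\1=\sum_{k\ge1}\frac{(-1)^{k-1}}{k!}L(-1)^{k-1}J_k\omega\equiv J_1\omega\equiv L(0)J\pmod{L(-1)F_{[0]}},
\]
by (\ref{skew}). Finally, $L(0)$ acts bijectively on $\{J\in F_{[1]}\mid J_0=0\}$, so every class occurs.
\end{proof}

\begin{lemma}\label{omega}
In case {\rm(A)}, a weight-preserving linear map $D$ satisfying $D(a_nb)=(Da)_nb+a_nDb$ kills $\omega$.
\end{lemma}

\begin{proof}
Put $\nu=D\omega$, so that $\nu_1=[D,L(0)]=0$. Skew symmetry gives $0=\nu_1\omega=2\nu-L(-1)L(1)\nu$. Hence $\nu=L(-1)u$ with $u\in V_1$, and $-2u_1=\nu_2=[D,L(1)]$. By self-duality, $L(1)V_1=0$ and the pairing $(u,v)\mapsto u_1v$ is nondegenerate on $V_1$ [Li1]. So $u_1V_1=0$ and $u=0$.
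\end{proof}

\subsection{Derivations as zero modes}

Put $y=1+x$. Call a family of rational functions of $y$ \emph{uniform} if its poles lie in $\{0,1,\infty\}$ and have bounded order at $0$ and $\infty$. Let $\DD$ be the space of $\alpha\in P^*$ such that, for each $a\in V$, the series $\alpha(Y(a,x)w)$, $w\in P$, are the expansions at $y=1$ of a uniform family. Define $(Y(a,y)\alpha)(w)$ to be the expansion of the same function at $y=0$. The next lemma is a form of Li's regular representation [Li3].

\begin{lemma}
$\DD$ is a weak $V$-module.
\end{lemma}

\begin{proof}
Fix $\alpha\in\DD$ and $a,b\in V$. For large $k$ and $m$, independent of $w$, the series
\[
y_1^ky_2^k(x_1-x_2)^m\alpha(Y(a,x_1)Y(b,x_2)w)
\]
has degree at most $2k+m$ in $x_1$. By locality the same holds in $x_2$, and the powers of both variables are bounded below. So the series is a Laurent polynomial, and $\alpha(Y(a,x_1)Y(b,x_2)w)$ is an expansion of a rational function $R(y_1,y_2)$.

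For each $n$, the coefficient of $y_1^{-n-1}$ in the expansion of $R$ at $y_1=0$ represents $(a_n\alpha)(Y(b,x_2)w)$. These functions of $y_2$ form a uniform family, so $a_n\alpha\in\DD$. The two products of $Y(a,y_1)$ and $Y(b,y_2)$, applied to $\alpha$ and evaluated at $w$, are thus the two iterated expansions of $R$ at the origin. By associativity in $P$, the expansion of $R$ for $|y_1-y_2|\ll|y_2|\ll1$ is $(Y(Y(a,y_1-y_2)b,y_2)\alpha)(w)$. This gives the Jacobi identity.
\end{proof}

Let $\alpha_0=\chi\pi$. For homogeneous $a$ and $w$, the series $\alpha_0(Y(a,x)w)$ is a multiple of a nonpositive power of $x$. So $\alpha_0\in\DD$, and $Y(a,y)\alpha_0$ is regular at $y=0$. Since $V$ is simple, $a\mapsto a_{-1}\alpha_0$ embeds $V$ in $\DD$.

\begin{lemma}\label{current}
There is $J\in\DD$ such that $J_0=D$ and $a(k)J=0$ for all $a\in V$ and $k>d$.
\end{lemma}

\begin{proof}
By Proposition \ref{func}, the $\rho(a,w)$, $w\in P$, form a uniform family with poles of order at most $\wt a+d-1$ at $y=0$. For large $M$ choose a rational function $\xi(y)$ whose only pole is at $1$, with $\xi=1+O(y^M)$ at $0$ and $\xi=O(y^{-M})$ at $\infty$. Put $L_\xi=\Res_x\xi\,Y(\omega,x)$, and define an operator $\partial$ on $P^*$ by $\partial\alpha=-\alpha\circ L_\xi$.

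By the residue theorem, for each $\alpha\in\DD$ we have $\partial\alpha=L(-1)\alpha$ once $M$ is large. In particular $\partial\alpha_0=0$. Since $D\omega=0$, we have $\lambda(Y(\omega,x)w)=\rho(\omega,w)$. So the residue theorem also shows that $K=\partial\lambda$ does not depend on $\xi$ for large $M$.

Now use
\[
[L_\xi,Y(a,x)]=\xi\,\frac{d}{dx}Y(a,x)+\sum_{j\ge1}\frac{\xi^{(j)}}{j!}Y(L(j-1)a,x)
\]
to compute $K(Y(a,x)w)$, and express $\lambda$ through $\rho$. Since $D$ commutes with all $L(n)$, the terms containing $\log y$ add up to $\log y\cdot\alpha_0(L_\xi Y(Da,x)w)=0$. What remains is
\begin{align*}
K(Y(a,x)w)={}&-\rho(a,L_\xi w)-\xi\frac{d}{dy}\rho(a,w)\\
&-\sum_{j\ge1}\frac{\xi^{(j)}}{j!}\rho(L(j-1)a,w)+\frac{\xi}{y}\,\alpha_0(Y(Da,x)w).
\end{align*}
This is a uniform family with poles of order at most $\wt a+d$ at $0$. Hence $K\in\DD$ and $a(k)K=0$ for $k>d$.

Fix $a$, and let $\rho(y)\in P^*((y))$ be the expansion of $\rho(a,\cdot)$ at $y=0$. For large $M$ the last formula gives
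\[
Y(a,y)K\equiv\Big(\partial-\frac d{dy}\Big)\rho(y)+y^{-1}Y(Da,y)\alpha_0\pmod{P^*[[y]]}.
\]
Take $M$ so large that $\partial$ also agrees with $L(-1)$ on the finitely many nonzero vectors $L(-1)^ia_nK$, $0\le i\le n$. After multiplication by $e^{-y\partial}$, the first term on the right is a derivative. By (\ref{skew}),
\[
-K_0a=\Res_ye^{-y\partial}Y(a,y)K=(Da)_{-1}\alpha_0 .
\]
So $J=-K$ has the required properties.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
By Lemma \ref{ext}, the kernel of $V_1\to\Der(V)$ is $\Ext^1(V,V)=0$. Let $D\in\Der(V)$, take $J$ from Lemma \ref{current}, and let $F\subset\DD$ be generated by $V$ and $J$.

In case (B), put $F^n=\{a(-n)J\mid a\in V\}$. Weak associativity gives $a(k)F^n\subset F^{n-k}$ (see [LL, Section 4.5]), and $F^n=0$ for $n<-d$. The external direct sum of the $F^n$ is therefore an admissible module mapping onto the submodule generated by $J$. So $F$ is semisimple, and there is a module projection $p:F\to V$. Then $p(J)_0=D$, and the same holds for the weight one component of $p(J)$. Thus $D$ is inner. Also $\Ext^2(V,V)=0$, since $\CC$ is semisimple.

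In case (A), $F\in\CC$. Let $I$ be the injective hull of $V$ and put
\[
\mathcal K=\{J'\in I_{[1]}\mid J'_0V\subset V\}.
\]
By Lemma \ref{omega}, $J'\mapsto J'_0$ maps $\mathcal K$ to $\Der(V)$. This map is onto: extend $V\subset I$ to a module map $F\to I$, and take the component in $I_{[1]}$ of the image of $J$. Its kernel is $L(-1)I_{[0]}$, by Lemma \ref{ext} and $\Ext^1(V,I)=0$. Applying Lemma \ref{ext} once more,
\[
\Ext^2(V,V)\cong\Ext^1(V,I/V)\cong\mathcal K/(V_1+L(-1)I_{[0]})\cong\Der(V)/V_1 .
\]

In both cases $N$ is the connected Lie subgroup of $\Aut(V)$ with Lie algebra $V_1$. If $V_1=\Der(V)$, it is the identity component, which has finite index. Otherwise it has smaller dimension than $\Aut(V)$, and hence infinite index. \qed

\section{Trace functions}

In this section $D\in\Der(V)$ is fixed and we prove Proposition \ref{func}. Subsection 3.1 gives the trace identities and reduces the proposition to a statement about functions on the imaginary axis. That statement is proved in Subsection 3.2 for case (A). For case (B) we estimate traces in Subsection 3.3 and prove modular invariance in Subsection 3.4.

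\subsection{Traces twisted by a derivation}

Following [Z], put $Y[a,z]=Y(e^{zL(0)}a,e^z-1)$. This is a vertex operator algebra structure on $V$, with conformal vector $\tilde\omega=\omega-\frac c{24}\1$ and grading operator $L[0]$, and it acts on every $V$-module. For a Laurent series $f(z)$ write $a\md f=\Res_zf(z)Y[a,z]$. If $f$ is a function of $y=e^z=1+x$ and $a$ is homogeneous, then
\begin{equation}\label{round}
a\md f=\Res_xf\,y^{\wt a-1}Y(a,x).
\end{equation}
Put $\phi=y/(y-1)$ and $\gamma=y/(y-1)^2$. Zhu's products are $a*b=a\md\phi b$ and $a\circ b=a\md\gamma b$, and $a\md1b\equiv a*b-b*a$ modulo $O(V)$.

Let $q=e^{2\pi i\tau}$ and
\[
\zeta(z,\tau)=\frac12+\sum_{n\ge0}\frac{q^ny}{1-q^ny}-\sum_{n\ge1}\frac{q^ny^{-1}}{1-q^ny^{-1}} .
\]
This function is odd, has period $2\pi i$, increases by $1$ under $z\mapsto z+2\pi i\tau$, and has residue $-1$ at $z=0$. By an \emph{elliptic function} we mean one with periods $2\pi i(\Z+\Z\tau)$ and no poles off this lattice. These are spanned by $1$ and the derivatives $\zeta^{(j)}$, $j\ge1$. The Weierstrass function $\wp=\zeta'+E_2/12$ has Laurent coefficients in $\C[E_4,E_6]$, where $E_{2j}$ is the normalized Eisenstein series.

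For $d\ge1$ let $\FF_d$ be the span of the functions $y^d/(y-1)^j$, $j\ge2d$. These are the rational functions whose only pole is at $1$ and which vanish to order at least $d$ at $0$ and $\infty$. For $f\in\FF_d$ put $\hat f(z)=\sum_{n\in\Z}f(z+2\pi in\tau)$. The space $\FF_1$ is spanned by the $z$-derivatives of $\gamma$, and $\hat\gamma=\zeta'$. So $\hat f$ is a constant linear combination of the $\zeta^{(j)}$, $j\ge1$. Moreover $\hat f-f=O(q^d)$ for $|z|\le1$.

Let $\YY$ be an intertwining operator of type $\binom{G}{P\,G}$ in $\CC$, and let $B$ be an operator on $G$ with $[B,a_n]=(Da)_n$ for all $a$ and $n$. Such a $B$ commutes with $L(0)$. It exists when $G$ is projective, because the self-extension of $G$ on which $a$ acts by $\left(\begin{smallmatrix}Y(a,x)&Y(Da,x)\\0&Y(a,x)\end{smallmatrix}\right)$ splits. Define formal series
\[
Z(w)=\tr_G\YY(w,1)q^{L(0)-c/24},\qquad Z^B(w)=\tr_GB\YY(w,1)q^{L(0)-c/24},
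\]
taking the trace on each $G_{[\mu]}$. All such functionals are extended linearly over series in $q$ and over functions of $\tau$. Put $\theta=q\,d/dq$.

\begin{lemma}[{[Z], [Ha2]}]\label{trace}
For $f=1$ or $f=\zeta^{(j)}$, $j\ge1$, we have
\[
Z(a\md fw)=0,\qquad Z^B(a\md fw)=-Z((Da)\md{f\zeta}w),
\]
and $\theta Z(w)=-Z(\tilde\omega\md\zeta w)$.
\end{lemma}

\begin{proof}
For $g=f$ or $f\zeta$, let $g_j^-$ and $g_j^+$ be the coefficients of $y^j$ in the expansions of $g$ for $|q|<|y|<1$ and $1<|y|<|q|^{-1}$, respectively. Then
\[
q^jf_j^-=f_j^+,\qquad q^j(f\zeta)_j^-=(f\zeta)_j^++f_j^+ .
\]
The Jacobi identity, applied to each power of $q$, gives
\[
\YY(a\md gw,1)=\sum_j\big(g_j^+a(j)\YY(w,1)-g_j^-\YY(w,1)a(j)\big).
\]
Let $H=1$ or $B$. By cyclicity of the trace,
\[
Z^H(a\md gw)=\sum_j\tr_G\big(g_j^+Ha(j)-q^jg_j^-a(j)H\big)\YY(w,1)q^{L(0)-c/24}.
\]
The sum is finite at each order in $q$: for $j>0$ the coefficients are divisible by $q^j$, and for $j<0$ the operator $a(j)$ raises weights by $|j|$. Taking $H=1$, $g=f$ gives the first identity. Comparing $H=B$, $g=f$ with $H=1$, $g=f\zeta$ gives the second. Taking $H=1$, $g=\zeta$, $a=\tilde\omega$ gives the third.
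\end{proof}

For a convergent $Z$ put $(Z|S)(w,\tau)=Z(\tau^{-L[0]}w,-1/\tau)$. We have
\begin{equation}\label{scale}
\tau^{-L[0]}a\md fw=(\tau^{-L[0]}a)\md{\tau f(\tau z)}\,\tau^{-L[0]}w ,
\end{equation}
and $\tau f(\tau z)$ is elliptic for $-1/\tau$ if $f$ is elliptic for $\tau$. Put $\tilde\zeta(z)=\zeta(z/\tau,-1/\tau)$. Comparing periods, residues and parity gives
\begin{equation}\label{legendre}
z=2\pi i(\tau\zeta-\tilde\zeta).
\end{equation}
Given $\pi:P\to V$, let $\Theta$ and $\Theta^D$ be the series $Z$ and $Z^B$ for $G=V$, $\YY=Y\circ\pi$ and $B=D$. Then $q^{c/24}\Theta(w)=\chi\pi(w)+O(q)$. The series $\Theta$ converges, by [Z] in case (A) and by Lemma \ref{growth} in case (B).

\begin{proposition}\label{phi}
There are a surjection $\pi:P\to V$ in $\CC$ and a linear map $\Phi$ from $P$ to germs at $t=\infty$ of functions of $\tau=it$, such that $\Phi(w)=O(e^{Ct})$ with $C$ independent of $w$, and
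\[
\Phi(a\md fw)=-\Theta((Da)\md{zf}w)\qquad(f=\zeta^{(j)},\ j\ge1).
\]
\end{proposition}

\noindent{\bf Proof of Proposition \ref{func}.}
Choose $d$ so that $q^{d+c/24}\Phi(w)\to0$ for all $w$. Put $\lambda(w)=\lim_{t\to\infty}q^{c/24}\Phi(w)$ on the subspace where this limit exists, and extend $\lambda$ linearly to $P$. For $f\in\FF_d$,
\[
q^{c/24}\Phi(a\md fw)=q^{c/24}\Phi(a\md{\hat f}w)+o(1)\longrightarrow-\chi\pi((Da)\md{zf}w).
\]
By (\ref{round}) this says that $\Res_xx^{-j}y^{\wt a+d-1}\rho(a,w)=0$ for all $j\ge2d$, which is the assertion. \qed

\subsection{The $C_2$-cofinite case}

Assume (A), and let $\pi:P\to V$ be the projective cover. We recall pseudo-traces. Let $\Lambda$ be a finite-dimensional algebra with a linear form $\varphi$ satisfying $\varphi(ab)=\varphi(ba)$. For an endomorphism of a finitely generated projective $\Lambda$-module, $\Tr^\varphi$ denotes $\varphi$ applied to its Hattori--Stallings trace. It satisfies $\Tr^\varphi(fg)=\Tr^\varphi(gf)$.

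Let $W\in\CC$ have a commuting right $\Lambda$-action for which it is projective, and let $\YY_0$ be a $\Lambda$-linear intertwining operator of type $\binom W{V\,W}$. The corresponding pseudo-trace function is $\Tr^\varphi_W\YY_0(v,1)q^{L(0)-c/24}$. By the theorem of Miyamoto [Mi], in the form proved by Huang [Hu2], these functions converge on the upper half plane and their span is $SL_2(\Z)$-invariant.

\begin{lemma}\label{honest}
There are a projective $G\in\CC$ and an intertwining operator of type $\binom G{P\,G}$ whose trace $Z$ converges and satisfies $\Theta=Z|S$.
\end{lemma}

\begin{proof}
By the theorem just quoted, the trace function of $V$ is the $S$-transform of a sum of pseudo-trace functions. We can take direct sums, so it suffices to write one pseudo-trace function, composed with $\pi$, as an ordinary trace on a projective module.

Identify $\CC$ with the finite-dimensional modules over a finite-dimensional algebra $E$. We claim that $U=P\boxtimes W$ is a projective $E\otimes\Lambda$-module. Let $M$ be a simple left $\Lambda$-module. Since $\boxtimes$ is exact and $W$ is $\Lambda$-projective,
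\[
\Tor^\Lambda_i(U,M)=P\boxtimes\Tor_i^\Lambda(W,M)=0\qquad(i>0).
\]
Also $U\otimes_\Lambda M=P\boxtimes(W\otimes_\Lambda M)$ is projective in $\CC$. Hence $\Tor_1^{E\otimes\Lambda}(U,M'\otimes M)=0$ for every simple $E$-module $M'$. Every simple $E\otimes\Lambda$-module has the form $M'\otimes M$, which proves the claim.

Let $G\to W$ be a projective cover in $\CC$, and let $m:G\otimes\Lambda\to W$ be the induced $\Lambda$-linear surjection. By the claim, $\YY_0(\pi w,x)=m\,\YY_1(w,x)$ for a $\Lambda$-linear intertwining operator $\YY_1$ of type $\binom{G\otimes\Lambda}{P\ W}$. Put $\YY(w,x)g=(1\otimes\varphi)\YY_1(w,x)m(g\otimes1)$. On each generalized weight space,
\[
\Tr^\varphi_Wm\YY_1(w,1)q^{L(0)}=\Tr^\varphi_{G\otimes\Lambda}\YY_1(w,1)m\,q^{L(0)}=\tr_G\YY(w,1)q^{L(0)}.\qedhere
\]
\end{proof}

\noindent{\bf Proof of Proposition \ref{phi} in case (A).}
Let $A=\C[E_4,E_6]$, and let $\mathcal E$ be the $A$-span of $1,\wp,\wp',\dots$. Let $R\subset P\otimes A$ be spanned by the $a\md fw$ with $f\in\mathcal E$. Suppose that $\sum_ia_i\md{f_i}w_i=0$ is a relation in $R$, and put $s(g)=\sum_i(Da_i)\md{f_ig}w_i$. The second identity of Lemma \ref{trace} gives
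\[
\Theta(s(\zeta))=0,\qquad Z(s(\zeta))=0,
\]
where $Z$ is as in Lemma \ref{honest}. These formal identities involve only convergent series, so they hold for every $\tau$.

Fix $\tau_0$. Apply $\tau_0^{-L[0]}$ to the relation, and substitute $\tau_0^{-4}E_4$, $\tau_0^{-6}E_6$ for $E_4$, $E_6$. By (\ref{scale}) and the homogeneity of $\wp$, the result is again a relation in $R$. The identity for $Z$ and this new relation, evaluated at $-1/\tau_0$, reads $(Z|S)(s(\tilde\zeta),\tau_0)=0$. So $\Theta(s(\tilde\zeta))=0$, and (\ref{legendre}) gives $\Theta(s(z))=0$.

Consequently $a\md fw\mapsto-q^{c/24}\Theta((Da)\md{zf}w)$ is a well-defined $A$-linear map from $R$ to germs of holomorphic functions at $q=0$. The field of meromorphic germs is a vector space over the fraction field of $A$, so it is an injective $A$-module. Hence the map extends to $P\otimes A$ with values in this field. Write the extension as $q^{c/24}\Phi$.

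Since $P$ is $C_2$-cofinite and $a\md\wp w$ equals $a_{-2}w$ plus terms of lower weight, $(P\otimes A)/R$ is finitely generated over $A$. So the poles of $q^{c/24}\Phi(w)$ have bounded order. Finally, the required identity passes from $1,\wp,\wp',\dots$ to the $\zeta^{(j)}$ by linearity. \qed

\subsection{Growth of traces in the rational case}

From now on assume (B), and take $P=V$. Let $Z_i$ be the trace function of $W_i$, let $h_i$ be its lowest weight, and put $\mu_i=h_i-c/24$. Lift the central primitive idempotents of $A(V)$ to vectors $e_i\in V$ with $\sum_ie_i=\1$. Write each $\omega*e_i-h_ie_i\in O(V)$ as a finite sum of products $a\circ b$. Choose $h$ so that $V_{\le h}$ strongly generates $V$ and contains $\omega$, the $e_i$, and all these $a$ and $b$.

Fix an $L[0]$-homogeneous basis of $V_{\le h}$. For $n\ge2$ let $S_n$ be the finite set of vectors
\[
X^1\md{z^{j_1}}\cdots X^s\md{z^{j_s}}\1\qquad(s\le n),
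\]
where the $X^l$ belong to this basis and every partial product has $L[0]$-weight between $0$ and $n$. The union of the $S_n$ spans $V$. Below, $C$ denotes constants which may change from line to line and do not depend on $n$, $m$ or $\tau$. The \emph{mass} of a linear combination is the sum of the absolute values of its coefficients.

\begin{lemma}\label{growth}
Let $W=W_i$, and let $H$ be $1$ or $B$. Then
\[
|\tr_{W(m)}Ho(v)|\le\exp(n^C+C\sqrt m)\qquad(v\in S_n,\ m\ge0).
\]
\end{lemma}

\begin{proof}
Fix a basis of $W(0)$ and an $L(0)$-homogeneous basis of $V_1\oplus\dots\oplus V_h$. A \emph{word} is a product of modes $X(k)$ of elements $X$ of the second basis. Its \emph{rank} is the sum of the weights of these elements. When it is applied to a vector of some $W(m)$, its \emph{height} is the largest level visited. A \emph{monomial} is a word with all $k<0$, applied to a basis vector of $W(0)$.

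\emph{Step 1.} Let $u\in V$ be fixed and homogeneous. Then $Y(u,x)$ is a combination of normally ordered products of derivatives of fields $Y(X,x)$, whose weights $\wt X$ add up to at most $\wt u$. In such a product the $X_j$ with $j\ge0$ act first, and each raises the level by less than $\wt X$. The $X_j$ with $j<0$ act last and raise the level. So the mode of $u$ from $W(m)$ to $W(m')$ is a combination of words of rank at most $\wt u$ and height at most $\max(m,m')+\wt u$. Its mass is polynomially bounded in $m+m'$.

\emph{Step 2.} Let $L\ge2$. Apply a word of rank $\ell$ and height at most $L-2h\ell$ to a basis vector of $W(0)$. If the result is not a monomial, move the rightmost $X(k)$ with $k\ge0$ to the right end. There it acts as zero or as a fixed matrix on $W(0)$. On the way we get at most $L$ commutators $[X(k),X'(k')]$. Each is a combination, of mass at most $L^C$, of modes of the vectors $X_jX'$, $j\ge0$, which have weight less than $\wt X+\wt X'$. By Step 1, we obtain a combination of words of rank at most $\ell-1$ and height at most $L-2h(\ell-1)$, of mass at most $\Gamma=L^C$.

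In particular the monomials span $W$. Interchanging adjacent modes changes a monomial by terms of lower rank, so the ordered monomials already span $W$ (cf.\ [KL]). Hence $\dim W(m)\le Ce^{C\sqrt m}$. For $m\le L$ define a norm on $W(m)$ by
\[
\|u\|=\inf\Big\{\sum|c_l|\,\Gamma^{\operatorname{rank}w_l}\ \Big|\ u=\sum c_lw_l,\ w_l\text{ monomials}\Big\}.
\]
By induction on $\ell$, a word of rank $\ell$ and height at most $L-2h\ell$ sends each basis vector of $W(0)$ to a vector of norm at most $\Gamma^\ell$.

\emph{Step 3.} For homogeneous $X$ we have $X\md{z^j}=\sum_{l\ge j}c_{jl}X_l$, where $c_{jl}$ is the coefficient of $x^l$ in $\log(1+x)^j(1+x)^{\wt X-1}$. Cauchy's estimate gives $|c_{jl}|\le C^{|j|+|l|+1}$. So $v\in S_n$ is a combination, of mass at most $\exp(n^C)$, of vectors $X^1_{k_1}\cdots X^s_{k_s}\1$ with $s\le n$ and $|k_l|\le n+h$. Apply $s$ times the formula
\[
(X_ku)_l=\sum_{j\ge0}(-1)^j\binom kj\big(X_{k-j}u_{l+j}-(-1)^ku_{k+l-j}X_j\big).
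\]
Each application raises the height by at most $|k|+h$. Levels are nonnegative, so only $j\le m+n^C$ occur, and $|\binom kj|\le(|k|+j+2)^{|k|}$. Hence on $W(m)$ the operator $o(v)$ is a combination of words of rank at most $hn$ and height at most $m+n^C$, of mass at most $(m+n)^{n^C}$.

\emph{Step 4.} A monomial of level $m$ has rank at most $hm$. So Step 2 applies, with $L=C(m+n^C)$, to each word of Step 3 acting on such a monomial. It gives $\|o(v)\|\le(m+n)^{n^C}$ on $W(m)$. Since $D$ preserves each $V_j$, we also have $\|B\|\le C(m+1)$ on $W(m)$. Now bound the trace by the dimension times the norm, and use $(m+n)^K\le n^K(2K)!\,e^{1+\sqrt m}$.
\end{proof}

Summing over $m$ shows that $Z_i$ and $Z_i^B$ converge on the upper half plane, and that on $S_n$ they are bounded by $\exp(n^C+C|\tau|+C/\im\tau)$. Therefore each of $Z_i$, $Z_i^B$, $Z_i|S$ and $Z_i^B|S$ satisfies
\begin{equation}\label{temp}
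|\Psi(v,\tau)|\le\exp\big(n^C+C|\tau|^2/\im\tau\big)\qquad(v\in S_n,\ \im\tau\ge1).
\end{equation}

\subsection{Modular invariance in the rational case}

A \emph{block} is a function $\Psi(v,\tau)$, linear in $v$ and holomorphic in $\tau$, such that $\Psi(a\md fv)=0$ for every elliptic $f$ and $\theta\Psi(v)=-\Psi(\tilde\omega\md\zeta v)$. Each $Z_i$ is a block by Lemma \ref{trace}. So is $Z_i|S$. The first condition follows from (\ref{scale}). For the second, (\ref{scale}) and $L[0]=\tilde\omega\md z$ give
\[
\theta(Z_i|S)(v)=-(Z_i|S)\big(\tilde\omega\md{(\tilde\zeta+z/2\pi i)/\tau}v\big),
\]
and we apply (\ref{legendre}).

\begin{theorem}\label{modular}
Let $V$ be rational, finitely strongly generated and of CFT type. Every block satisfying {\rm(\ref{temp})} is a linear combination of $Z_1,\dots,Z_r$. In particular the span of the $Z_i$ is $SL_2(\Z)$-invariant.
\end{theorem}

\begin{proof}
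Let $\Psi$ be such a block. In Steps 1--3 we take $\tau=it$ with $t\ge1$, and put $m_n(t)=\max_{v\in S_n}|\Psi(v,it)|$.

\emph{Step 1: a differential inequality.} We claim that there is a constant $\kappa$ such that
\begin{equation}\label{ode}
|(\theta-\mu_i)\Psi(e_i*v)|\le Cn^3|q|\,m_{n+\kappa}(t)\qquad(v\in S_n).
\end{equation}
For $f=\phi$ or $\gamma$, the Jacobi identity gives
\[
(a\md fb)*v=\sum_{j\ge0}a\Big\langle\frac{f^{(j)}}{j!}\Big\rangle b\md{(-z)^j\phi}v-\sum_{j\ge0}b\Big\langle\frac{\phi(z)f^{(j)}(-z)}{j!}\Big\rangle a\md{z^j}v .
\]
When $f=\phi$, the term $j=0$ of the first sum is $a*(b*v)$. In every other term the function $g$ in the leftmost operator lies in $\FF_1$. By Cauchy's estimate, $|g(z)|\le Ce^{-|\re z|}$ for $|\re z|\ge2$, uniformly in $j$. So the Taylor coefficients of $g-\hat g$ are at most $C|q|$. Inside $\Psi$ we may replace $g$ by $g-\hat g$, because $\hat g$ is elliptic.

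For fixed $a,b\in V_{\le h}$, only $O(n)$ values of $j$ contribute, and each of the two operators contributes $O(n)$ modes. Hence both $\Psi((a\circ b)*v)$ and $\Psi((a*b)*v-a*(b*v))$ are bounded by the right side of (\ref{ode}). Moreover
\[
(\theta+c/24)\Psi(u)=\Psi(\omega\md{\tfrac12-\zeta}u),\qquad \tfrac12-\zeta=\phi+O(q).
\]
So, up to errors of the permitted size,
\[
(\theta+c/24)\Psi(e_i*v)\approx\Psi(\omega*(e_i*v))\approx\Psi((\omega*e_i)*v)\approx h_i\Psi(e_i*v).
\]
This proves (\ref{ode}).

\emph{Step 2: subtracting traces.} Say that $\Psi$ has \emph{order} $s$ if $\Psi(v)=O(|q|^s)$ for every $v$. Choose $s_0$ so negative that (\ref{temp}) gives order $s_0$, and such that no $\re\mu_i$ lies in $s_0+\Z$. Suppose that $\Psi$ has order $s\in s_0+\Z$. Then $\Psi(u)=O(|q|^{s+1})$ whenever $u$ maps to $[A(V),A(V)]$, since $\Psi$ kills $a\md1b$ and $a\md{\hat\gamma}b$.

Integrate (\ref{ode}). If $\re\mu_i>s+1$, then $\Psi(e_i*v)=O(|q|^{s+1})$. If $\re\mu_i<s+1$, then
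\[
\Psi(e_i*v)=q^{\mu_i}g_i(v)+O(|q|^{s+1})
\]
for a linear functional $g_i$. It vanishes whenever $e_i*v$ maps to $[A(V),A(V)]$, so $g_i(v)=c_i\tr_{W_i(0)}o(v)$ for a constant $c_i$. Also $c_i=0$ if $\re\mu_i<s$. Since $v=\sum_ie_i*v$, the block $\Psi-\sum c_iZ_i$ has order $s+1$.

No subtraction occurs once $s>\max_i\re\mu_i$. So after subtracting a linear combination of the $Z_i$ we may assume that $\Psi$ has every order. It still satisfies (\ref{temp}), and we must show that it is zero.

\emph{Step 3: the rate of decay.} Put $M_n(s)=\sup_{t\ge1}|q|^{-s}m_n(t)$. By (\ref{temp}), after lowering $s_0$ by an integer if necessary, $M_n(s_0)\le\exp(n^C)$. Let $s\in s_0+\Z_{\ge0}$. Integrate (\ref{ode}) from $t=\infty$ if $\re\mu_i<s+1$, and from $t=1$ for the finitely many other pairs $(i,s)$. This gives
\[
M_n(s+1)\le Cn^3M_{n+\kappa}(s),
\]
with $C$ independent of $s$. Hence for fixed $n$ there is $K>1$ such that $M_n(s_0+l)\le\exp(l^K)$ for all large $l$. Taking $l=\lfloor t^{1/K}\rfloor$, we find for $v\in S_n$ and large $t$ that
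\[
|\Psi(v,it)|\le\exp(-t^{1+1/K}).
\]

\emph{Step 4: vanishing.} Choose $1<p<1+1/K$. By (\ref{temp}), the function $F(u)=e^{-Cu}\Psi(v,i+iu)$ is bounded on the sector $|\arg u|\le\pi/2p$ if $C$ is large. So $F(u^{1/p})$ is bounded and holomorphic on the right half plane. By Step 3 it decays faster than every exponential on the positive axis. The Phragm\'en--Lindel\"of theorem shows that it is zero. Thus $\Psi=0$.

It follows that $S$ preserves the span of the $Z_i$. So does $\tau\mapsto\tau+1$, which multiplies each $Z_i$ by a constant.
\end{proof}

\noindent{\bf Proof of Proposition \ref{phi} in case (B).}
The operator $S$ is injective on the finite-dimensional span of the $Z_i$, so it is onto. Hence $\Theta=\sum_ic_iZ_i|S$ for some constants $c_i$. By Lemma \ref{trace} and (\ref{scale}), for elliptic $f$ we have
\[
\Theta^D(a\md fv)=-\Theta((Da)\md{f\zeta}v),\qquad
\sum_ic_i(Z_i^B|S)(a\md fv)=-\Theta((Da)\md{f\tilde\zeta}v).
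\]
By (\ref{legendre}), the map
\[
\Phi=2\pi i\Big(\tau\,\Theta^D-\sum_ic_iZ_i^B|S\Big)
\]
satisfies the required identity. It has the required growth by (\ref{temp}). \qed

\medskip
This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{EGNO}
\bibitem[ABD]{ABD} T. Abe, G. Buhl and C. Dong, Rationality, regularity, and $C_2$-cofiniteness, \emph{Trans. Amer. Math. Soc.} 356 (2004).
\bibitem[ALM]{ALM} D. Adamovi\'c, X. Lin and A. Milas, ADE subalgebras of the triplet vertex algebra $W(p)$: A-series, \emph{Commun. Contemp. Math.} 15 (2013).
\bibitem[AM]{AM} D. Adamovi\'c and A. Milas, On the triplet vertex algebra $W(p)$, \emph{Adv. Math.} 217 (2008).
\bibitem[BF]{BF} C. Beem and A. Ferrari, Free field realisation of boundary vertex algebras for Abelian gauge theories in three dimensions, arXiv:2304.11055.
\bibitem[CG]{CG} K. Costello and D. Gaiotto, Vertex operator algebras and 3d $N=4$ gauge theories, arXiv:1804.06460.
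\bibitem[DG]{DG} C. Dong and R. Griess, Automorphism groups and derivation algebras of finitely generated vertex operator algebras, \emph{Michigan Math. J.} 50 (2002).
\bibitem[DLM1]{DLM1} C. Dong, H. Li and G. Mason, Twisted representations of vertex operator algebras, \emph{Math. Ann.} 310 (1998).
\bibitem[DLM2]{DLM2} C. Dong, H. Li and G. Mason, Modular-invariance of trace functions in orbifold theory and generalized moonshine, \emph{Comm. Math. Phys.} 214 (2000).
\bibitem[DN]{DN} C. Dong and K. Nagatomo, Automorphism groups and twisted modules for lattice vertex operator algebras, arXiv:math/9808088.
\bibitem[DZ]{DZ} C. Dong and W. Zhang, Rational vertex operator algebras are finitely generated, arXiv:0806.2346.
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor Categories}, Amer. Math. Soc., 2015.
\bibitem[Ha1]{Ha1} J. Han, Derivations of rational vertex operator algebras are inner, arXiv:2606.05854.
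\bibitem[Ha2]{Ha2} J. Han, Inner derivations and automorphism groups of vertex operator algebras, arXiv:2611.28814.
\bibitem[Hu1]{Hu1} Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, \emph{J. Pure Appl. Algebra} 213 (2009).
\bibitem[Hu2]{Hu2} Y.-Z. Huang, Modular invariance of (logarithmic) intertwining operators, \emph{Comm. Math. Phys.} 405 (2024).
\bibitem[KL]{KL} M. Karel and H. Li, Certain generating subspaces for vertex operator algebras, \emph{J. Algebra} 217 (1999).
\bibitem[LL]{LL} J. Lepowsky and H. Li, \emph{Introduction to Vertex Operator Algebras and Their Representations}, Birkh\"auser, 2004.
\bibitem[Li1]{Li1} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, \emph{J. Pure Appl. Algebra} 96 (1994).
\bibitem[Li2]{Li2} H. Li, The physics superselection principle in vertex operator algebra theory, \emph{J. Algebra} 196 (1997).
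\bibitem[Li3]{Li3} H. Li, Regular representations of vertex operator algebras, \emph{Commun. Contemp. Math.} 4 (2002).
\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.
\bibitem[Mi]{Mi} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, \emph{Duke Math. J.} 122 (2004).
\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} 9 (1996).
\end{thebibliography}

\end{document}
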